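\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Lem}{Lemma}
\newtheorem*{thm}{Theorem}
\newtheorem{Thm}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\I}{\mathcal I}
\newcommand{\M}{\mathcal M}
\newcommand{\B}{\mathcal B}
\newcommand{\D}{\mathcal D}
\newcommand{\A}{\mathcal A}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\title[The Gradient Flow Tree]{Universality of the Gradient Flow Tree of a Random Polynomial}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the gradient flow of $|p_N|^2$ for a random polynomial $p_N$ of large degree $N$. Two flow lines descend from each critical point, and these lines join the zeros into a tree, the Newtonian graph. The known pairing of zeros and critical points describes one of the two lines. Our principal result describes the tree: after $o(N)$ edges are changed, it is a uniform random recursive tree. This holds for every Hermitian Gaussian ensemble, for independent zeros with a regular density, for Ginibre characteristic polynomials, and for arbitrary polynomials whose zeros have been randomly perturbed. A proportion $2^{-k}$ of the basins of attraction have $k$ channels to infinity, and we find the law of the channel widths. The proof rotates the critical values one at a time.
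\end{abstract}

\maketitle

\section{Introduction}

Let $p$ be a polynomial of degree $N$ in one complex variable. The descending gradient flow of $|p|^2$ has the same trajectories as Newton's flow $\dot z=-p(z)/p'(z)$. Its sinks are the zeros of $p$ and its saddles are the critical points. For generic $p$, the two trajectories descending from a critical point end at two different zeros. Joining each such pair by an edge gives the \emph{Newtonian graph} $T(p)$. It records which basins of attraction are adjacent, and its edges are the transpositions that generate the monodromy of $p$. Smale \cite{Sm} asked which graphs arise. In the generic case the answer is the following.

\begin{thm}[Shub--Tischler--Williams \cite{STW}]
The Newtonian graph of a generic polynomial is a tree, and every tree occurs.
\end{thm}

Hanin \cite{H1} drew these flow lines for Gaussian random polynomials and found that zeros and critical points come in pairs. The two members of a pair are at distance of order $1/N$ \cite{H2,H3}. Thus one of the two trajectories leaving a typical critical point is very short. Pairing does not say where the other one ends, and so it leaves the tree undetermined.

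We prove that a random polynomial selects a very particular kind of tree, and that the choice does not depend on the ensemble. Up to $o(N)$ edges, $T(p_N)$ is the tree obtained by adding vertices one at a time and attaching each to a uniformly chosen earlier vertex.

\subsection{Definitions and Notation}\label{S:Def}
We take polynomials to be monic and identify $p(z)=\prod_k(z-z_k)$ with its vector of zeros in $\C^N$. We call $p$ \emph{generic} if it has $N-1$ critical values with distinct moduli and distinct arguments, none of them in $[0,\infty)$. For a zero $z_l$ put
\[
E_l=\sum_{k\ne l}\frac1{z_l-z_k},\qquad Q_l=\sum_{k\neq l}\frac1{|z_l-z_k|^2}.
\]
The zeros of a random polynomial are assumed to have a joint density $f\in W^{1,1}_{loc}(\C^N)$, not necessarily symmetric. With $\partial_k=\partial/\partial z_k$, its Fisher information is
\[
\I=\sum_{k=1}^N\int_{\C^N}\frac{|\partial_kf|^2}{f}.
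\]

\begin{definition}
A sequence $p_N$ of random polynomials of degree $N$ is \emph{diffuse} if the following hold.
\begin{enumerate}
\item[(D1)] The empirical measure $\mu_N$ of the zeros converges weakly in probability to a nonrandom probability measure $\mu$ on $\C$.
\item[(D2)] There is $A$ such that $\E\,\#\{(k,l):k\ne l,\ |z_k-z_l|\le r\}\le AN^2r^2$ for all $N$ and $r>0$.
\item[(D3)] $\I=o(N^3/\log N)$.
\end{enumerate}
\end{definition}

Condition (D3) says roughly that the law of the zeros is smooth on a scale slightly larger than $1/N$.

Our main example is the \emph{Hermitian Gaussian ensemble} of a smooth positive Hermitian metric on $\mathcal O(1)\to\C P^1$. Such a metric is given by a smooth weight $\phi$ on $\C$ with $\Delta\phi>0$, for which $\phi(1/\zeta)+\log|\zeta|^2$ extends to $\zeta=0$ with the same two properties. Let $\omega=\frac1{4\pi}\Delta\phi\,dx\,dy$, a probability measure. Let $P$ be a standard complex Gaussian vector in the space of polynomials of degree at most $N$ with the norm
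\[
\|P\|^2=\int_\C|P|^2e^{-N\phi}\,d\omega .
\]
Then $p_N$ is $P$ divided by its leading coefficient, with its zeros listed in random order. The weight $\phi=\log(1+|z|^2)$ gives the $SU(2)$ polynomials.

The \emph{random recursive tree} $R_n$ has vertices $1,\dots,n$ and root $1$. Each $k\ge2$ chooses its parent uniformly in $\{1,\dots,k-1\}$, independently. For trees $T,T'$ with $N$ vertices, $\dist(T,T')$ is the least number of edges of $T$ that must be replaced to obtain a tree isomorphic to $T'$.

A \emph{pendant subtree} of $T$ is a component with fewer than $N/2$ vertices that is left when one edge is deleted. It is rooted at the endpoint of that edge. For a finite rooted tree $\tau$ with $|\tau|$ vertices, let $n_\tau(T)$ be the number of pendant subtrees isomorphic to $\tau$, and set
\[
\nu(\tau)=\frac{\Pb(R_{|\tau|}\cong\tau)}{|\tau|(|\tau|+1)}.
\]

\subsection{Informal Discussion of Results}
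Let the level $r$ of the lemniscate $\{|p|=r\}$ increase, and measure length along it by the change of $\arg p$. Because of pairing, the large components of the lemniscate usually absorb one zero at a time. Each absorption inserts an arc of length $2\pi$, which belongs to the basin of the new zero. The new zero is joined to the zero whose basin contains the insertion point. Every basin occupies the same length $2\pi$. So if there were one large component and the insertion points were independent and uniform, $T(p)$ would be exactly a random recursive tree.

The insertion points are not independent, since Gaussian zeros repel. They are not uniform either, unless the ensemble is radial. It is also awkward to reveal the zeros one at a time, because a single zero changes $\arg p$ by order one everywhere.

We therefore use the critical values as coordinates on the space of polynomials. Rotating one critical value slides one insertion point and keeps all the others \emph{exactly} fixed. If the critical point is paired, this rotation essentially moves one zero by a distance of order $1/N$, and the law of $p_N$ barely changes. It follows that the insertion points in a short arc of the lemniscate are nearly independent and uniform. The proof never has to locate a long flow line.

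\subsection{Formal Statement of Results}

\begin{Thm}[Universality of the Newtonian Graph]\label{T:Tree}
Let $p_N$ be diffuse and let $R_N$ be an independent random recursive tree. Then
\[
\frac1N\dist\big(T(p_N),R_N\big)\longrightarrow0\qquad\text{in probability}.
\]
For every finite rooted tree $\tau$, we have $n_\tau(T(p_N))/N\to\nu(\tau)$ in probability.
\end{Thm}

\begin{remark}
Looijenga \cite{Loo} showed that the polynomials with prescribed generic critical values are classified by trees with labelled edges. Giving all these topological types equal weight produces the uniform labelled tree, in which the proportion of leaves tends to $1/e$. For a diffuse polynomial the proportion tends to $1/2$.
\end{remark}

Next we describe the basins. Let $a$ be a zero of a generic $p$, of degree $k$ in $T(p)$. Then $p$ maps the basin of $a$ conformally onto the plane minus $k$ radial slits. The slits start at the critical values of the $k$ edges at $a$ (see \cite{STW,KMS}). Write $\theta(a)\in(\R/2\pi\Z)^k$ for their directions, in any order. The basin has $k$ channels to infinity, whose angular widths are the angles between consecutive slits divided by $N$.

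\begin{Thm}[Shape of the Basins]\label{T:Basins}
Let $p_N$ be diffuse, let $k\ge1$, and let $\psi$ be a bounded measurable symmetric function on $(\R/2\pi\Z)^k$. Then
\[
\frac1N\sum_{a:\ \deg a=k}\psi(\theta(a))\longrightarrow 2^{-k}\int\psi(\theta)\,\frac{d\theta}{(2\pi)^k}\qquad\text{in probability}.
\]
\end{Thm}

In particular, half of the basins have a single channel. The channel widths of a basin with $k$ channels are distributed as the spacings of $k$ independent uniform points on a circle of length $2\pi/N$.

\begin{Thm}[Ensembles]\label{T:Examples}
The conclusions of Theorems \ref{T:Tree} and \ref{T:Basins} hold in each of the following cases.
\begin{enumerate}
\item $p_N$ is drawn from any Hermitian Gaussian ensemble. Here, moreover,
\[
\E\,\big|n_\tau(T(p_N))/N-\nu(\tau)\big|\le C_{\phi,\tau}N^{-1/50}.
\]
\item The zeros are independent with a common bounded density $g$ such that $\sqrt g\in W^{1,2}(\C)$, or they are independent and uniform on a disc.
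\item The zeros are the eigenvalues of a complex Ginibre matrix.
\item $z_k=a_k+\sigma\xi_k$. Here the $a_k=a_k^{(N)}$ are arbitrary points of the closed unit disc, the $\xi_k$ are independent standard complex Gaussians, and $\sigma>0$ is fixed.
\item As in {\rm(4)}, but the $a_k$ are $cN^{-1/2}$-separated for some fixed $c>0$, and $\sigma=\sigma_N\le1$ satisfies $\sigma_NN/\sqrt{\log N}\to\infty$.
\end{enumerate}
\end{Thm}

\begin{remark}
Some noise is needed in (5). Take $p(z)=z\prod_{i=1}^m(z^m-r_i^m)$ with $r_i=(m+i)/2m$. Its zeros are $cN^{-1/2}$-separated. By Rolle's theorem its Newtonian graph consists of $m$ paths leaving the origin, so it has only $m\approx\sqrt N$ leaves.
\end{remark}

All three theorems follow from one estimate at fixed $N$. For an integer $2\le K<N/2$, a \emph{window} is an arc of a large lemniscate along which $\arg p$ increases by $2\pi K$. In Section \ref{S:Windows} we define $N$ windows and give each a \emph{code}. The code is either a failure symbol $\dagger$ or a point of the box
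\[
\B_K=\prod_{k=1}^{K-1}(-1,k+1).
\]
It lists the insertion points in the window, and it determines the corresponding part of $T(p)$. Choose one of the $N$ windows uniformly and independently of $p$. Let $\Delta_K$ be the total variation distance between the law of its code and the uniform law on $\B_K$.

\begin{Thm}[Law of the Code]\label{T:Code}
Let $p$ be a random polynomial of degree $N$, and let $M,\eta,\beta>0$ satisfy
\begin{equation}\label{E:Good}
\E\,\#\big\{l:\ |E_l|<M\ \text{ or }\ Q_l>\eta|E_l|^2\big\}\le\beta N .
\end{equation}
Then, with an absolute constant $C$,
\[
\Delta_K\le CK^3\varepsilon,\qquad \varepsilon:=\beta+\eta+\frac1N+\frac{\sqrt{\I\,(\eta+1/N)}}{M}.
\]
\end{Thm}

For Hermitian Gaussian ensembles we obtain $\Delta_K\le C_\phi K^3N^{-1/7}\log N$. The description therefore holds in total variation for pieces of the tree whose size is a small power of $N$. Our results do not determine the diameter of $T(p_N)$. They also do not cover ensembles, such as Kac polynomials, whose zeros concentrate on a curve.

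\subsection{Pairing Versus Global Structure}
Pairing was predicted by Dennis and Hannay \cite{DH} and established by Hanin \cite{H1,H2,H3}. The distance within a pair and its fluctuations are studied in \cite{KS,OW,Feng}. These works concern the short trajectory. Nazarov, Sodin and Volberg \cite{NSV} study the flow of a different potential, which includes the metric and has bounded basins.

The closest earlier work is by Epstein, Hanin and Lundberg \cite{EHL}. They study the lemniscate tree of Catanese and Paluszny \cite{CP}, which records the order in which lemniscate components merge. For independent zeros they use pairing to show that it has $o(N)$ branch points. Lemma \ref{L:Pair} below is a version of their argument. The lemniscate tree forgets \emph{where} components merge, and that is what determines $T(p)$ and the monodromy. We know of no earlier limit theorem for the Newtonian graph in any of the ensembles above.

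Several of our tools are classical. Critical values as coordinates are due to Lyashko and Looijenga \cite{Loo}. Descriptions of a polynomial by cutting and gluing circles appear in \cite{CP,Th}, and twisting is familiar in polynomial dynamics \cite{BH,DP}. The limit theory of recursive trees is due to Aldous \cite{Ald}. The new ingredients are the near invariance of a random polynomial under twisting and the exact product structure of a window.

\subsection{Outline of Paper}
Section \ref{S:Background} recalls facts about recursive trees and level curves. Sections \ref{S:Twist} and \ref{S:Windows} define twists and windows, and are deterministic. Section \ref{S:Pairing} shows that twists nearly preserve the law of $p$. The theorems are proved in Sections \ref{S:ProofCode}--\ref{S:ProofEx}. Constants $c,C$ may change from line to line, and they are absolute in Sections \ref{S:Twist}--\ref{S:ProofCode}.

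\section{Background}\label{S:Background}

\subsection{Random Recursive Trees}
In a rooted tree, the \emph{fringe subtree} at a vertex consists of that vertex and its descendants. We use two known facts \cite{Ald,HJ}.
\begin{enumerate}
\item[(R1)] The proportion of vertices of $R_n$ with fringe subtree isomorphic to $\tau$ differs from $\nu(\tau)$ by at most $C_\tau n^{-1/2}$ in $L^1$.
\item[(R2)] The proportion of vertices of $R_n$ with exactly $k-1$ children tends to $2^{-k}$ in probability.
\end{enumerate}
For $n>2|\tau|$, the number of fringe subtrees isomorphic to $\tau$ differs from $n_\tau(R_n)$ by at most one. Write $d(\tau)$ for the number of children of the root. Since $\E\,d(R_k)=\sum_{i<k}1/i$,
\begin{equation}\label{E:MeanDeg}
\sum_\tau\nu(\tau)d(\tau)=\sum_{i\ge1}\frac1i\sum_{k>i}\frac1{k(k+1)}=1 .
\end{equation}

\begin{Lem}\label{L:Edit}
Let $T_N,T_N'$ be random trees with $N$ vertices. Suppose that for both of them $n_\tau/N\to\nu(\tau)$ in probability for every $\tau$. Then $\dist(T_N,T'_N)/N\to0$ in probability.
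\end{Lem}

\begin{proof}
Root each tree at a centroid, so that its pendant subtrees are its fringe subtrees with fewer than $N/2$ vertices. Fix $\ell$ and consider the pendant subtrees that are maximal among those with at most $\ell$ vertices. They are disjoint. The number of them of type $\tau$ is
\[
n_\tau-\sum_{|\tau'|\le\ell}m(\tau',\tau)\,n_{\tau'},
\]
where $m(\tau',\tau)$ counts the children of the root of $\tau'$ with fringe subtree $\tau$. Hence all but $o(N)$ of them can be matched isomorphically between the two trees. Together they contain $\sum_{|\tau|\le\ell}n_\tau d(\tau)$ edges. By \eqref{E:MeanDeg} this is an arbitrarily large proportion of all edges when $\ell$ is large.
\end{proof}

\subsection{Level Curves}\label{S:Level}
Let $\M\subset\C^N$ be the open set of polynomials having $N-1$ critical values with distinct nonzero moduli. Number the critical points $c_j$ so that $v_j=p(c_j)$ satisfy $0<|v_1|<\dots<|v_{N-1}|$. Choose radii, depending only on these moduli, with
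\[
0<r_0<|v_1|<r_1<\dots<|v_{N-1}|<r_{N-1}.
\]
Put $L_j=\{|p|=r_j\}$, and orient and measure $L_j$ by $d\arg p/2\pi$. Each component of $L_j$ is a circle whose length is the number of zeros it encloses. So $L_0$ consists of $N$ circles of length $1$, and $L_{N-1}$ is one circle of length $N$. A point of $L_j$ is \emph{integral} if $p>0$ there.

The argument of $p$ is constant on flow lines. The two trajectories ascending from $c_j$ meet $L_j$ in the two \emph{upper points} of $j$. The two descending ones meet $L_{j-1}$ in the two \emph{lower points}. The descending flow gives a bijective local isometry
\[
\Phi_j:L_j\setminus\{\text{upper points}\}\longrightarrow L_{j-1}\setminus\{\text{lower points}\}.
\]
The upper points lie on one circle $C_j$ of $L_j$ and cut it into two arcs of integer length. Under $\Phi_j$ each arc closes up, at a lower point, into a circle of $L_{j-1}$. For generic $p$, the edge $j$ of $T(p)$ joins the zeros whose basins contain the two lower points.

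Call $j$ \emph{simple} if one of the two arcs has length $1$, and \emph{branching} otherwise. Call $j$ \emph{regular} if it is simple and $C_j$ has length $n\ge K+3$. Let $j$ be regular, and take a length coordinate $y$ on $C_j$ whose origin is integral. Write the short arc as $[x,x+1]$ with $x\in\R$. The long arc closes up into a circle of length $n-1$. This circle has a length coordinate in which
\begin{equation}\label{E:Glue}
\Phi_j(y)=y\quad\text{for } x+1-n<y<x,\qquad \Phi_j(y)=y-1\quad\text{for } x+1<y<x+n .
\end{equation}
The two formulas are equivalent. The lower point on this circle is $x$, and $x\equiv\arg v_j/2\pi\pmod1$.

\begin{Lem}\label{L:Irregular}
If $b$ indices are branching, then at most $(K+2)(b+1)$ indices are not regular.
\end{Lem}

\begin{proof}
The successive mergers form a rooted binary tree whose leaves are the zeros and whose internal nodes are the indices $j$. Exactly $b$ internal nodes have no leaf as a child, so exactly $b+1$ have two leaves as children. Every $j$ for which $C_j$ has length at most $K+2$ is such a node or an ancestor of one. Lengths increase strictly towards the root, so each such node accounts for at most $K+1$ indices.
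\end{proof}

\section{Twisting the Critical Values}\label{S:Twist}

For a critical point $c_j$ write
\[
y_k=y_k^{(j)}=\frac1{z_k-c_j},\qquad S_r=\sum_{k=1}^Ny_k^r .
\]
Then $S_1=0$ and $S_2=-p''(c_j)/p(c_j)\ne0$. Subtracting the equations $S_1=0$ for two critical points gives
\begin{equation}\label{E:Orth}
\sum_ky_k^{(i)}y_k^{(j)}=0\qquad(i\ne j).
\end{equation}

\begin{Lem}\label{L:Twist}
Almost every $p\in\C^N$ is generic. There is a smooth action $s\mapsto\Theta^s$ of $\R^{N-1}$ on $\M$ that fixes $\sum z_k$ and multiplies each $v_j$ by $e^{2\pi is_j}$. It preserves a measure $\lambda$ with a smooth positive density. Its $j$th one-parameter subgroup $\Theta_j^s$ is the flow of the vector field
\begin{equation}\label{E:Field}
V_j:\qquad \dot z_k=2\pi i\,X_k,\qquad X_k=y_k/S_2 .
\end{equation}
\end{Lem}

\begin{proof}
Since $p'(c_i)=0$, we have $d\log v_i=\sum_ky_k^{(i)}dz_k$. By \eqref{E:Orth} and $S_1=0$, the holomorphic field $X$ attached to $c_j$ satisfies $X\log v_i=\delta_{ij}$ and $X\sum z_k=0$. The translation field $(1,\dots,1)$ changes $\sum z_k$ and fixes every $v_i$. Hence
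\[
\Lambda=\Big(\sum z_k,\,v_1,\dots,v_{N-1}\Big)
\]
is a local biholomorphism wherever the zeros and critical points are simple. It follows that non-generic polynomials form a null set.

The map $\Lambda$ from $\M$ to $\C\times\{0<|v_1|<\dots<|v_{N-1}|\}$ is proper. Otherwise there would be polynomials with $\sum z_k=0$, bounded critical values and unbounded zeros. Rescale so that the largest zero has modulus $1$ and pass to a limit. The limit has $\sum z_k=0$, a nonzero root, and only the critical value $0$. This is impossible, because a polynomial with $m$ distinct zeros has $m-1$ critical points that are not zeros.

So $\Lambda$ is a covering, and the rotations of the $v_j$ lift to $\M$. Let $\lambda$ be the pullback of Lebesgue measure by $\Lambda$.
\end{proof}

The radii $r_j$ are constant on an orbit and are never critical. Since $\R^{N-1}$ is simply connected, we can identify $L_j(\Theta^sp)$ with $L_j(p)$ by continuing the solutions of $p(z)=w$ for $|w|=r_j$. This identification preserves $\arg p$ and lengths.

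\begin{Lem}\label{L:Slide}
Under this identification, $\Phi_j$ and its upper and lower points depend only on $s_j$. Regularity of $j$ does not depend on $s$. If $j$ is regular, then \eqref{E:Glue} holds for $\Theta^sp$ in the same two coordinates, with $x$ replaced by $x+s_j$.
\end{Lem}

\begin{proof}
The upper and lower points depend continuously on $s$, and at these points $\arg p=\arg v_j+2\pi s_j$. So they all advance by exactly $s_j$, and the lengths of the two arcs do not change. Away from the upper points, $\Phi_j(y)$ is continuous in $(s,y)$ and has the same value of $\arg p$ as $y$. For fixed $y$ it is therefore locally constant in $s$. This proves the first two claims.

For the last claim, consider the connected set $\{(s,y):x+s_j+1-n<y<x+s_j\}$. On it, $\Phi_j(y)-y$ is continuous with values in $\Z/(n-1)\Z$. It vanishes at $s=0$, so it vanishes identically.
\end{proof}

\section{Windows and Their Codes}\label{S:Windows}

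\subsection{Definition}
The trajectory ascending from an integral point of $L_{N-1}$ has asymptotic direction $2\pi m/N$ for some $m\in\Z/N\Z$. We label that point $m$. By continuity, twisting preserves the labels. The \emph{window} $m$ is the open arc $(m,m+K)\subset L_{N-1}$.

We follow this arc down through the levels $j=N-1,N-2,\dots$. Suppose the current arc $W\subset L_j$ is open, has integral endpoints, and has length $k+1\ge2$. There are three cases.
\begin{enumerate}
\item[(a)] $W$ contains no upper point of $j$. Replace $W$ by $\Phi_j(W)$.
\item[(b)] $W$ contains an upper point and $j$ is regular. Take the coordinate in which $W=(0,k+1)$. The short arc is $[x,x+1]$ for a unique $x\in(-1,k+1)$. Record $j_k=j$ and $x_k=x$. Replace $W$ by the arc $(0,k)\subset L_{j-1}$ in the coordinate of \eqref{E:Glue}.
\item[(c)] $W$ contains an upper point and $j$ is not regular. Stop, and let the code be $\dagger$.
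\end{enumerate}
We finish when the length reaches $1$. The procedure must finish or stop, since the circles of $L_0$ have length $1$. If it finishes, the \emph{code} is $x=(x_1,\dots,x_{K-1})\in\B_K$ and the \emph{steps} are $J=(j_1<\dots<j_{K-1})$.

In case (b), the inverse of $\Phi_j$ on the new arc is
\begin{equation}\label{E:Lift}
y\mapsto y\quad(y<x_k),\qquad y\mapsto y+1\quad(y>x_k).
\end{equation}
It maps the new arc into the old one, even when the short arc covers an endpoint of $W$.

\begin{Lem}\label{L:Count}
For given $p$ and $j$, case {\rm(b)} or {\rm(c)} occurs at level $j$ for at most $2K$ windows.
\end{Lem}

\begin{proof}
Let $e$ be an upper point of $j$. The points just to the right of $e$ ascend to the points just to the right of some $e'\in L_{N-1}$. If $e$ lies in the current arc of window $m$, then by \eqref{E:Lift} these points lie in $(m,m+K)$. This leaves at most $K$ values of $m$ for each upper point.
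\end{proof}

\subsection{Product Structure}
Let $\A_{m,J}\subset\M$ be the set on which window $m$ finishes with steps $J$.

\begin{Lem}\label{L:Box}
Let $p\in\A_{m,J}$ have code $x$, and let $x'\in\B_K$. Put $s_{j_k}=x_k'-x_k$ for each $k$, and $s_j=0$ for $j\notin J$. Then $\Theta^sp\in\A_{m,J}$, and its code is $x'$. Consequently $\A_{m,J}$ is the product of a slice $\{x=\mathrm{const}\}$ with $\B_K$, and $\lambda$ is the product of a measure on the slice with Lebesgue measure.
\end{Lem}

\begin{proof}
We check, going down, that $p$ and $\Theta^sp$ have the same arcs. At a level $j\notin J$ nothing changes, by Lemma \ref{L:Slide}. At level $j_k$ the short arc has moved to $[x_k',x_k'+1]$. Since $x_k'\in(-1,k+1)$, one of its endpoints still lies in $(0,k+1)$, so case (b) occurs. The new arc is $(0,k)$ in a coordinate that does not depend on $s$, again by Lemma \ref{L:Slide}.

This gives the product decomposition. In the local coordinates $(\sum z_k,|v_j|,\arg v_j)$, the density of $\lambda$ does not depend on the arguments. Since $x_k\equiv\arg v_{j_k}/2\pi$, the measure $\lambda$ is a product.
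\end{proof}

\subsection{The Tree of a Code}
For almost every $x\in\B_K$ we define a forest $\mathcal T(x)$ on the vertices $-,+,1,\dots,K$, with roots $-,+,1$. We build it by partitioning $(0,k)$, up to finitely many points, into $k$ \emph{units} $U_1,\dots,U_k$ of length $1$. Start with $U_1=(0,1)$. To pass from $k$ to $k+1$, first choose the parent of $k+1$ and the new unit:
\begin{itemize}
\item if $x_k\in U_i$, the parent is $i$ and the new unit is $(x_k,x_k+1)$;
\item if $x_k<0$, the parent is $-$ and the new unit is $(0,1)$;
\item if $x_k>k$, the parent is $+$ and the new unit is $(k,k+1)$.
\end{itemize}
Then move the old units by \eqref{E:Lift}. Give the new edge the \emph{mark} $2\pi x_k \bmod 2\pi$. A vertex is \emph{interior} if it has a parent and that parent is not $\pm$. All descendants of an interior vertex are interior.

Each unit projects bijectively to $\R/\Z$, up to finitely many points. So do $(-1,0)$ and $(k,k+1)$. Therefore, when $x$ is uniform on $\B_K$, vertex $k+1$ chooses its parent uniformly among the $k+2$ earlier vertices, independently of the past. The marks are independent, uniform, and independent of the forest. In other words:
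\begin{equation}\label{E:Ideal}
\text{for uniform $x$, the forest $\mathcal T(x)$ is $R_{K+2}$ without its first two edges.}
\end{equation}
The expected number of non-interior vertices is $O(\log K)$.

\begin{Lem}\label{L:Embed}
Let $p$ be generic, and let window $m$ have code $x\ne\dagger$. To each interior vertex $i$ of $\mathcal T(x)$ corresponds a zero $a_i$, with distinct zeros for distinct vertices, such that:
\begin{enumerate}
\item the fringe subtree at $i$ is isomorphic to a pendant subtree of $T(p)$ rooted at $a_i$;
\item the marks on this subtree and on the edge above it are the arguments of the corresponding critical values;
\item the basin of $a_i$ meets $L_{N-1}$ inside the window $m$.
\end{enumerate}
\end{Lem}

\begin{proof}
Let $a_i$ be the zero enclosed by the short circle of step $j_{i-1}$. At level $j_{i-1}$ its basin is the short arc, which is the unit $U_i$ because $i$ is interior. The units are moved by the ascending flow. So at every higher level the basin of $a_i$ is still $U_i$, up to finitely many points, and it lies in the current arc. This gives (3), and it shows that the $a_i$ are distinct.

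We now list the edges of $T(p)$ at $a_i$. There is none with $j<j_{i-1}$, since $a_i$ is still alone in its circle at level $j_{i-1}-1$. There is the edge $j_{i-1}$. An edge $j>j_{i-1}$ ends at $a_i$ exactly when one of its lower points lies in $U_i$. By genericity, such a point is not an endpoint of a piece of $U_i$.

This cannot happen in case (a), where the new arc lies in the image of $\Phi_j$. In case (b), with $j=j_k$, it happens exactly when $x_k\in U_i$. Then $k+1$ is a child of $i$, and the other end of the edge is $a_{k+1}$. Applying this to $i$ and to all its descendants proves (1), since $K<N/2$. Claim (2) follows from $x_k\equiv\arg v_{j_k}/2\pi$.
\end{proof}

\section{Pairing and Near Invariance under Twisting}\label{S:Pairing}

Say that $c_j$ is \emph{$(M,\eta)$-dominated} by $z_l$ if
\[
|y_l|\ge M\qquad\text{and}\qquad\sum_{k\ne l}|y_k|^2\le\eta|y_l|^2 .
\]
Suppose $\eta<1$. Then $j$ clearly determines $l$. Also $l$ determines $j$: if $z_l$ dominated both $c_i$ and $c_j$, then \eqref{E:Orth} and Cauchy--Schwarz would give $|y_l^{(i)}y_l^{(j)}|\le\eta|y_l^{(i)}y_l^{(j)}|$.

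\begin{Lem}[Pairing]\label{L:Pair}
There is an absolute $\eta_0>0$ with the following property. If $p\in\M$, $|E_l|\ge M$ and $Q_l\le\eta|E_l|^2$ with $\eta\le\eta_0$, then $z_l$ $(M/2,16\eta)$-dominates some $c_j$, and this $j$ is simple.
\end{Lem}

\begin{proof}
Use the coordinate $w=E_l(z-z_l)$. The other zeros $w_k$ satisfy $\sum1/w_k=-1$ and $\sum|w_k|^{-2}\le\eta$. Hence on $|w|\le3$,
\[
p=\mathrm{const}\cdot w\,e^{w+h(w)},\qquad h(w)=\sum_{k\ne l}\Big[\log\Big(1-\frac w{w_k}\Big)+\frac w{w_k}\Big]=O(\eta).
\]
By Rouch\'e's theorem there is a critical point $c_j$ with coordinate $w_*=-1+O(\eta)$. Then $|y_l|\ge|E_l|/2$ and $\sum_{k\ne l}|y_k|^2\le4Q_l$. This gives the domination.

On the circle $|w|=|w_*|$, the function $\log|p|$ is, up to a constant, $C^2$-close to $\cos\arg w$. It therefore has exactly two critical points on the circle, and $w_*$ is its minimum. So $|p|\ge|v_j|$ on the circle. Along the radius through $w_*$, the second derivative of $\log|p|$ at $w_*$ is close to $-1$. Hence one of the two components of $\{|p|<|v_j|\}$ adjacent to $c_j$ lies inside the circle. It contains only the zero $z_l$, so $j$ is simple.
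\end{proof}

Now let $p$ be random and write its law as $\rho\,d\lambda$.

\begin{Lem}[Near Invariance]\label{L:Invariance}
Assume \eqref{E:Good} and $K\sqrt\eta\le c_0$, where $c_0$ is a small absolute constant. Then the expected number of branching indices is at most $\beta N$, and
\[
\frac1N\sum_{j=1}^{N-1}\ \sup_{|s|\le K+1}\big\|\rho\circ\Theta_j^s-\rho\big\|_{L^1(\lambda)}\le CK\varepsilon .
\]
\end{Lem}

\begin{proof}
Let $\D_j$ be the set of $p$ for which $c_j$ is $(M/2,16\eta)$-dominated. Let $\D_j'$ be the set for which it is $(M/4,256\eta)$-dominated. Each zero not counted in \eqref{E:Good} gives, by Lemma \ref{L:Pair}, its own simple index $j$ with $p\in\D_j$. This proves the first claim and shows that
\begin{equation}\label{E:FewBad}
\sum_j\Pb(p\notin\D_j)\le\beta N .
\end{equation}

\smallskip\noindent{\it Twisting preserves domination.} Differentiating $S_1=0$ gives $\partial_kc_j=y_k^2/S_2$. Hence
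\[
\partial_ky_i=-y_i^2\Big(\delta_{ik}-\frac{y_k^2}{S_2}\Big),\qquad
X\log y_i=-\frac{y_i^2}{S_2}+\frac{y_iS_3}{S_2^2}.
\]
On $\D_j'$, with dominating zero $z_l$, we have $S_r=y_l^r(1+O(\eta))$ for $r=2,3,4$. So $X\log y_l=O(\eta)$, and $X\log y_i=O(\sqrt\eta)$ for $i\neq l$. Start the flow \eqref{E:Field} in $\D_j$. For $|s|\le K+1$, as long as the orbit stays in $\D_j'$, every $|y_i|$ changes by a factor less than $2$, provided $c_0$ is small. By continuity,
\begin{equation}\label{E:Stay}
\Theta_j^s(\D_j)\subset\D_j'\qquad\text{for }|s|\le K+1 .
\end{equation}

\smallskip\noindent{\it The divergence is small.} The same formulas give
\[
\sum_k\partial_ky_k=-S_2+\frac{S_4}{S_2},\qquad XS_2=-\frac{2S_4}{S_2}+\frac{2S_3^2}{S_2^2}.
\]
Therefore
\begin{equation}\label{E:Div}
\sum_k\partial_kX_k=-1+\frac{3S_4}{S_2^2}-\frac{2S_3^2}{S_2^3}.
\end{equation}
On $\D_j'$ this is $-1+3-2+O(\eta)=O(\eta)$. There we also have $|X_l|\le C/M$ and $\sum_{k\ne l}|X_k|^2\le C\eta/M^2$. Write $|\partial f|^2=\sum_k|\partial_kf|^2$. The Euclidean divergence of $fV_j$ is $2\operatorname{Re}\sum_k\partial_k(2\pi ifX_k)$, so on $\D_j'$
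\[
|\dv(fV_j)|\le C\eta f+\frac CM\big(|\partial_lf|+\sqrt\eta\,|\partial f|\big).
\]
At a given $p$, different indices $j$ have different dominating zeros. Summing over $j$ and using Cauchy--Schwarz,
\begin{equation}\label{E:SumDiv}
\sum_j\int_{\D_j'}|\dv(fV_j)|\le CN\eta+\frac CM\big(\sqrt{N\I}+N\sqrt{\eta\I}\big)\le CN\varepsilon .
\end{equation}

\smallskip\noindent{\it Conclusion.} Since $V_j$ preserves $\lambda$, the measure $(V_j\rho)\,d\lambda$ has Lebesgue density $\dv(fV_j)$. The function $\rho$ lies in $W^{1,1}_{loc}(\M)$, so it is absolutely continuous along almost every orbit. Both $\rho$ and $\rho\circ\Theta_j^s$ have integral $1$. Using \eqref{E:Stay}, for $|s|\le K+1$ we get
\[
\|\rho\circ\Theta_j^s-\rho\|_{L^1(\lambda)}=2\int(\rho-\rho\circ\Theta_j^s)_+\,d\lambda
\le2\,\Pb(p\notin\D_j)+2|s|\int_{\D_j'}|\dv(fV_j)| .
\]
Now sum over $j$ and apply \eqref{E:FewBad} and \eqref{E:SumDiv}.
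\end{proof}

\section{Law of the Code: Proof of Theorem \ref{T:Code}}\label{S:ProofCode}

We may assume $K\sqrt\eta\le c_0$, since otherwise the bound is trivial for large $C$. By Lemmas \ref{L:Irregular}, \ref{L:Count} and \ref{L:Invariance}, the code of a uniformly chosen window satisfies
\begin{equation}\label{E:Fail}
\Pb(\dagger)\le\frac{2K}N(K+2)(\beta N+1)\le CK^2\varepsilon .
\end{equation}

Fix $m$ and $J$, and use the product structure of Lemma \ref{L:Box}. Let $\mathsf A_k$ denote averaging over $x_k\in(-1,k+1)$, and put $\bar\rho=\mathsf A_1\cdots\mathsf A_{K-1}\rho$ on $\A_{m,J}$. The measure $\bar\rho\,d\lambda$ gives $\A_{m,J}$ the same mass as $\rho\,d\lambda$, and under it the code is exactly uniform. Hence
\begin{equation}\label{E:TV}
\Delta_K\le\Pb(\dagger)+\frac1N\sum_{m,J}\int_{\A_{m,J}}|\rho-\bar\rho|\,d\lambda .
\end{equation}

The operators $\mathsf A_k$ are contractions of $L^1(\A_{m,J},\lambda)$, and
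\[
\rho-\bar\rho=\sum_k\mathsf A_1\cdots\mathsf A_{k-1}(\rho-\mathsf A_k\rho).
\]
Changing $x_k$ means applying $\Theta^s_{j_k}$ with $|s|\le K+1$. Therefore
\[
|\rho-\mathsf A_k\rho|\le D_{j_k},\qquad\text{where}\quad D_j:=\int_{-K-1}^{K+1}|\rho\circ\Theta_j^s-\rho|\,ds .
\]
By Lemma \ref{L:Count}, for given $p$ and $j$ there are at most $2K$ pairs $(m,J)$ with $p\in\A_{m,J}$ and $j\in J$. So the last term of \eqref{E:TV} is at most
\[
\frac1N\sum_{m,J}\sum_{j\in J}\int_{\A_{m,J}}D_j\,d\lambda\le\frac{2K}N\sum_j\int_\M D_j\,d\lambda\le CK^3\varepsilon,
\]
by Lemma \ref{L:Invariance}. Together with \eqref{E:Fail}, this proves the theorem. \qed

\section{The Tree and the Basins: Proof of Theorems \ref{T:Tree} and \ref{T:Basins}}\label{S:ProofTree}

We first show that Theorem \ref{T:Code} applies to diffuse sequences. In this section constants may depend on $A$.

\begin{Lem}\label{L:Diffuse}
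Let $l$ be uniform in $\{1,\dots,N\}$ and independent of $p_N$. Under {\rm(D2)},
\begin{equation}\label{E:Q}
\Pb(Q_l>tN\log N)\le C/t\qquad(1\le t\le N).
\end{equation}
Under {\rm(D1)} and {\rm(D2)}, $\lim_{\delta\to0}\limsup_N\Pb(|E_l|<\delta N)=0$. If $p_N$ is diffuse, then $\Delta_K\to0$ for every fixed $K$.
\end{Lem}

\begin{proof}
By (D2), the expected number of other zeros within distance $r$ of $z_l$ is at most $ANr^2$. So with probability at least $1-A/N$ there is none within $1/N$. The zeros at distance more than $1/N$ contribute at most $CN\log N$ to $\E Q_l$. Markov's inequality gives \eqref{E:Q}.

Next, (D1) and (D2) imply $\mu\otimes\mu\{|z-w|<r\}\le Ar^2$. The averages of $\mu$ over discs of radius $r/2$ are therefore bounded in $L^2(\C)$, so $\mu$ has a density $g\in L^2$. Its Cauchy transform $G(z)=\int(z-w)^{-1}d\mu(w)$ lies in $W^{1,2}_{loc}$ and satisfies $\bar\partial G=\pi g$. The gradient of a Sobolev function vanishes almost everywhere on its zero set. Hence $\mu\{G=0\}=0$.

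Let $\kappa_r(z)=\bar z/\max(|z|,r)^2$. This function is continuous, vanishes at infinity, and satisfies $|1/z-\kappa_r(z)|\le|z|^{-1}\mathbf 1_{|z|<r}$. By (D2),
\[
\E\,\big|E_l/N-\kappa_r*\mu_N(z_l)\big|\le2Ar,\qquad\|G-\kappa_r*\mu\|_{L^1(\mu)}\le2Ar .
\]
By (D1), $\kappa_r*\mu_N\to\kappa_r*\mu$ uniformly, in probability. So $E_l/N$ converges in law to $G(z)$ with $z\sim\mu$. This proves the second claim.

Finally, apply Theorem \ref{T:Code} with
\begin{equation}\label{E:Choice}
M=\delta N,\qquad\eta=\frac{t\log N}{\delta^2N},\qquad\beta=\Pb(|E_l|<\delta N)+\frac Ct .
\end{equation}
For fixed $\delta\le1\le t$, the last term of $\varepsilon$ is $O\big(\sqrt{\I\log N/N^3}\big)$, which tends to $0$ by (D3). Let $N\to\infty$, then $\delta\to0$ and $t\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{T:Tree} and \ref{T:Basins}]
We may assume $0\le\psi\le1$. Let $\Psi(a)$ be one of the following functions of a zero $a$, with the stated value of $\gamma$:
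\begin{itemize}
\item the indicator that $a$ is the root of a pendant subtree isomorphic to $\tau$, with $\gamma=\nu(\tau)$;
\item $\psi(\theta(a))\mathbf 1_{\deg a=k}$, with $\gamma=2^{-k}(2\pi)^{-k}\int\psi$.
\end{itemize}
A vertex is the root of at most one pendant subtree, so in the first case $\sum_a\Psi(a)=n_\tau$.

By Lemma \ref{L:Embed}, the sum of $\Psi(a_i)$ over the interior vertices of a window is a function $Y(x)$ of its code. Let $Y_1(x)$ be the number of interior vertices. Set $Y(\dagger)=Y_1(\dagger)=0$, and write $x^{(m)}$ for the code of window $m$.

Let $Kw_a$ be the number of windows in which $a$ corresponds to an interior vertex. By Lemma \ref{L:Embed}(3), $0\le w_a\le1$. Thus
\[
0\le\sum_a\Psi(a)-\frac1K\sum_mY(x^{(m)})=\sum_a\Psi(a)(1-w_a)\le\sum_m\Big(1-\frac{Y_1(x^{(m)})}K\Big).
\]
Divide by $N$, take expectations, and replace the code of a random window by a uniform $x\in\B_K$. By \eqref{E:Ideal},
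\begin{equation}\label{E:Transfer}
\E\,\Big|\frac1N\sum_a\Psi(a)-\gamma\Big|\le2\Delta_K+\frac{C\log K}K+\E_x\Big|\frac{Y(x)}K-\gamma\Big| .
\end{equation}

In the first case, the last term is at most $C_\tau K^{-1/2}$, by \eqref{E:Ideal} and (R1).

In the second case, condition on the unmarked forest. Then $Y$ is a sum over the interior vertices with $k-1$ children. Each term has mean $(2\pi)^{-k}\int\psi$ and shares marks with at most $k$ other terms. So the conditional variance is $O(kK)$. By (R2), the last term of \eqref{E:Transfer} tends to $0$ as $K\to\infty$.

Let $N\to\infty$, using Lemma \ref{L:Diffuse}, and then $K\to\infty$. This proves Theorem \ref{T:Basins} and the convergence of $n_\tau/N$. Lemma \ref{L:Edit} and (R1) complete the proof of Theorem \ref{T:Tree}.
\end{proof}

\section{Ensembles: Proof of Theorem \ref{T:Examples}}\label{S:ProofEx}

\subsection{Hermitian Gaussian Ensembles}
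Constants may now depend on $\phi$. Condition (D1) holds with $\mu=\omega$ by \cite{SZ}. The only other input from the theory of these ensembles is the diagonal asymptotic \cite{Z}
\begin{equation}\label{E:Bergman}
\E|P(z)|^2e^{-N\phi(z)}=N+O(1),\qquad\text{uniformly in }z .
\end{equation}
We use the Kac--Rice formulas in the form of \cite{HKPV}. Let $d(z,w)\le|z-w|$ be the chordal distance.

\subsubsection*{Local estimates}
For $|a|\le1$ put $w=u/\sqrt N$ and
\[
F(u)=N^{-1/2}P(a+w)\exp\Big(-N\big[\tfrac12\phi(a)+\partial\phi(a)w+\tfrac12\partial^2\phi(a)w^2\big]\Big).
\]
By \eqref{E:Bergman}, $\E|F(u)|^2=e^{\alpha|u|^2}+o(1)$, where $\alpha=\partial\bar\partial\phi(a)>0$. The covariance is holomorphic in $(u,\bar v)$, and it is determined by its diagonal. By normal families,
\begin{equation}\label{E:BF}
\E F(u)\overline{F(v)}=e^{\alpha u\bar v}+o(1),
\end{equation}
with all derivatives, locally uniformly in $u,v$ and uniformly in $a$. For $|a|>1$ we use the same construction for $\zeta^NP(1/\zeta)$ at the point $1/a$.

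It follows that the intensity of zeros is at most $CN\omega$. Write $F[\cdots]$ for divided differences. For bounded $u,v$, \eqref{E:BF} shows that the covariance of $(F(u),F[u,v])$ is uniformly nondegenerate. So the covariance determinant of $(F(u),F(v))$ is at least $c|u-v|^2$. Given $F(u)=F(v)=0$, we have $F'(u)=(u-v)F[u,u,v]$, and likewise for $F'(v)$. Conditioning does not increase Gaussian variances. The two-point function of the zeros of $F$ is therefore locally bounded:
\[
\frac{\E\big[|F'(u)F'(v)|^2\,\big|\,F(u)=F(v)=0\big]}{\pi^2\det\operatorname{Cov}(F(u),F(v))}\le C|u-v|^2 .
\]

This gives (D2), even for the distance $d$, when $r\le N^{-1/2}$. It also bounds the second moment of the number of zeros in a chordal disc of radius $N^{-1/2}$. For $N^{-1/2}\le r\le1$, Minkowski's inequality bounds the second moment in a disc of radius $Cr$ by $C(Nr^2)^2$. The sphere can be covered by $O(r^{-2})$ such discs so that every pair at distance at most $r$ lies in one of them. This proves (D2).

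\subsubsection*{Fisher information}
Changing variables from coefficients to zeros and integrating out the leading coefficient gives
\[
f=c_N\,\|p\|^{-2N-2}\prod_{i<j}|z_i-z_j|^2 .
\]
Fix all zeros except $z_k$, and let $q_k=p/(z-z_k)$. Then $\|p\|^2=\|q_k\|^2|z_k-z^*|^2+B$ for some $z^*\in\C$ and $B>0$. Away from the other zeros,
\[
-\partial_k\bar\partial_k\log f\le(N+1)\frac{\|q_k\|^2}{\|p\|^2}.
\]
Integration by parts gives $\int|\partial_kf|^2/f=-\int f\,\partial_k\bar\partial_k\log f$. There are no boundary terms, since $f$ is smooth and $\partial_kf=O(|z_k|^{-5})$. Also $\|P\|^2$ has mean $N+1$ and is independent of $p$. Hence
\[
\I\le\E\sum_k\int\frac{|P(w)|^2e^{-N\phi(w)}}{|w-z_k|^2}\,d\omega(w).
\]

We evaluate the sum by Kac--Rice. At a zero $a$, the relevant law is that of $P$ given $P(a)=0$, biased by $|P'(a)|^2$. By Wick's formula, the bias at most doubles the second moment of $P(w)$. By \eqref{E:Bergman}, and by \eqref{E:BF} applied to $F(u)-F(0)$,
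\[
\E\big[|P(w)|^2e^{-N\phi(w)}\,\big|\,P(a)=0\big]\le CN\min\big(1,Nd(a,w)^2\big).
\]
Therefore
\begin{equation}\label{E:FisherHGE}
\I\le CN^2\iint\frac{\min(1,Nd(a,w)^2)}{d(a,w)^2}\,d\omega(w)\,d\omega(a)\le CN^2\log N .
\end{equation}
So (D3) holds, and the ensemble is diffuse.

\subsubsection*{The rate}
At a zero $z_l=a$ with $|a|\le1$,
\[
E_l=\frac{P''(a)}{2P'(a)}=N\partial\phi(a)+\sqrt N\,\frac{F''(0)}{2F'(0)} .
\]
For $|a|>1$, the same computation in the other chart gives $|E_l-N\partial\phi(a)|\le1+\sqrt N|F''(0)/2F'(0)|$. Under the biased law, \eqref{E:BF} gives
\[
\Pb\big(|F''(0)|\ge s|F'(0)|\big)\le\frac{\E[|F''(0)|^2\mid F(0)=0]}{s^2\,\E[|F'(0)|^2\mid F(0)=0]}\le\frac C{s^2}.
\]

We also have $\omega\{|\partial\phi|\le2\delta\}\le C\delta$. Indeed, $|\partial\phi(z)|\ge1/(2|z|)$ outside a large disc, so that region contributes $O(\delta^2)$. The disc is covered by finitely many squares, on each of which $\phi_{xx}\ge c$ or $\phi_{yy}\ge c$. Each square contributes $O(\delta)$.

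For a uniformly chosen $l$, these estimates give
\[
\Pb(|E_l|<\delta N)\le C\Big(\delta+\frac1{\delta^2N}\Big).
\]
Take $\delta=1/t=N^{-1/7}$ in \eqref{E:Choice}. By \eqref{E:FisherHGE}, $\varepsilon\le CN^{-1/7}\log N$, and so $\Delta_K\le CK^3N^{-1/7}\log N$. Choosing $K=\lfloor N^{1/25}\rfloor$ in \eqref{E:Transfer} gives the rate $N^{-1/50}$. This proves (1).

\subsection{The Remaining Ensembles}
In case (2), conditions (D1) and (D2) are immediate, and $\I=O(N)$. For the uniform law on a disc, take $g_N$ proportional to $\chi^2$, where the radial cutoff $\chi$ falls linearly from $1$ to $0$ over a width $1/(N\log N)$ at the boundary. This changes the joint law of the zeros by $o(1)$ in total variation. The modified ensemble has $\I=O(N^2\log N)$, so it is diffuse.

In case (3), scale the matrix so that $f=c_N\prod_{i<j}|z_i-z_j|^2e^{-N\sum|z_k|^2}$. Condition (D1) is the circular law. The eigenvalues are determinantal with intensity at most $N/\pi$ \cite{HKPV}, which gives (D2). The integration by parts used above gives $\I=N^2$.

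In cases (4) and (5), $\I=N/\sigma^2$, so (D3) holds. The measures $\E\mu_N$ are tight, and by independence $\mu_N$ concentrates around its mean. So every subsequence has a further subsequence satisfying (D1), which suffices for convergence in probability. In case (4), (D2) holds because the densities of the $z_k$ are bounded.

It remains to check (D2) in case (5). Let $s=cN^{-1/2}$ be the separation, and fix $l$. Each $z_l-z_k$ has the law of $a_l-a_k+\sqrt2\sigma\xi$. If $r\ge s/2$, every disc of radius $r$ contains $O(Nr^2)$ of the points $a_k$. Hence $\sum_{k\ne l}\Pb(|z_l-z_k|\le r)\le CNr^2$. If $r<s/2$, the same sum is at most
\[
Cr^2\sum_{k\ne l}\sigma^{-2}e^{-|a_k-a_l|^2/8\sigma^2}\le\frac{Cr^2}{s^2}\le CNr^2,
\]
by comparison with an integral. This completes the proof. \qed

\end{document}
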